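# Lipschitz chain approximation and isoperimetric inequalities without curvature or dimension bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that integral $k$-currents can be approximated in normal mass by Lipschitz chains, with convergence of parametrized volumes, in every complete metric space that is locally Lipschitz $(k-1)$-connected and has local coning inequalities for Lipschitz cycles. This extends Stadler's theorem from CAT(0) spaces to all Banach spaces, all spaces with a conical bicombing, and all CAT($\kappa$) spaces. Lipschitz connectivity alone suffices for $k\le2$, and we show that it does not suffice for any $k\ge3$. We also prove that Lipschitz connectivity implies Euclidean isoperimetric inequalities, and that these do not imply coning inequalities. This answers three questions of Basso, Wenger and Young.

## 1. Introduction

Let $X$ be a complete metric space. We write $\mathbf I_k(X)$ for the integral currents of Ambrosio–Kirchheim [AK], $\mathbf M$ for mass, and $\mathbf N(T)=\mathbf M(T)+\mathbf M(\partial T)$. Closed balls and neighborhoods are denoted by $B(x,r)$ and $B(A,r)$.

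A *Lipschitz $k$-chain* is a finite integer combination $\alpha=\sum m_i\sigma_i$ of distinct Lipschitz maps $\sigma_i:\Delta^k\to X$, with $m_i\neq0$. It induces a current $[\alpha]$. Its carrier and volume are
$$\operatorname{car}\alpha=\bigcup_i\sigma_i(\Delta^k),\qquad \operatorname{Vol}(\alpha)=\sum_i|m_i|\int_{\Delta^k}\mathbf J(\operatorname{md}\sigma_i).$$
Here $\operatorname{md}$ is the metric differential. For a seminorm $s$ on $\mathbb R^k$, $\mathbf J(s)$ is the maximum of $|\det(\xi_1,\dots,\xi_k)|$ over linear forms with $|\xi_i|\le s$. This is the Jacobian that corresponds to mass. Under an upper curvature bound, $\operatorname{Vol}$ is the parametrized Hausdorff volume.

The space $X$ is *Lipschitz $m$-connected* if there is $c$ such that, for $0\le j\le m$, every $L$-Lipschitz map $S^j\to X$ has a $cL$-Lipschitz extension to the ball.

### Previous results

Federer and Fleming [FF] proved that Lipschitz chains are $\mathbf N$-dense in $\mathbf I_k(\mathbb R^N)$. The best known extensions are the following.

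* Goldhirsch [Go] treats compactly supported currents in locally compact spaces with a Lipschitz extension property, called local property L.
* Basso, Wenger and Young [BWY, Corollary 1.5] treat Lipschitz $(k-1)$-connected spaces of finite Nagata dimension.
* Stadler [St, Theorems 1.1 and 1.2] treats all CAT(0) spaces. He also obtains convergence of volumes and can prescribe the boundary as a singular chain.

In Banach spaces with the metric approximation property, De Pauw [DP] proved polyhedral approximation of compactly supported chains in the flat norm.

Three questions are left open in [BWY, §1], where each is answered positively for (quasiconvex) spaces of finite Nagata dimension.

1. Does Lipschitz $(k-1)$-connectivity imply that Lipschitz chains are $\mathbf N$-dense in $\mathbf I_k(X)$?
2. Does Lipschitz $m$-connectivity imply the Euclidean isoperimetric inequality $\operatorname{Fillvol}_X(Z)\le C\,\mathbf M(Z)^{(m+1)/m}$ for integral $m$-cycles?
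3. Do Euclidean isoperimetric inequalities imply the coning inequality $\operatorname{Fillvol}_X(Z)\le C\operatorname{diam}(\operatorname{spt}Z)\,\mathbf M(Z)$?

### New results

We consider two conditions on a subset $A\subset X$. Each asserts the existence of constants $c\ge1$ and $r_0>0$.

**(L$_m$)** For $0\le j\le m$ and $L\le r_0$, every $L$-Lipschitz map $S^j\to B(A,r_0)$ extends to a $cL$-Lipschitz map from the ball to $X$.

**(C$_m$)** For $2\le j\le m$, $x\in B(A,r_0)$, $r\le r_0$ and $\varepsilon>0$, every Lipschitz $j$-cycle $\beta$ in $B(x,r)$ bounds a Lipschitz chain in $B(x,cr)$ of volume at most $cr\operatorname{Vol}(\beta)+\varepsilon$.

Call $A$ *$k$-regular* if it satisfies (L$_{k-1}$) and (C$_{k-1}$). The second condition is vacuous for $k\le2$. Both conditions pass to subsets, to finite unions and to sufficiently small neighborhoods $B(A,t)$. So if every point is $k$-regular, then every compact set is.

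**Theorem A.** *Let $k\ge1$, let $X$ be a complete metric space in which every point is $k$-regular, and let $T\in\mathbf I_k(X)$.*

*(i) There are Lipschitz $k$-chains $\alpha_i$ with*
$$\mathbf N(T-[\alpha_i])\to0,\qquad \operatorname{Vol}(\alpha_i)\to\mathbf M(T),\qquad \operatorname{Vol}(\partial\alpha_i)\to\mathbf M(\partial T).$$

*(ii) Suppose that $\operatorname{spt}T$ is $k$-regular, for instance compact. Let $\beta$ be a Lipschitz cycle with $[\beta]=\partial T$. For all $\varepsilon,\delta>0$ there is a Lipschitz chain $\alpha$ in $B(\operatorname{spt}T\cup\operatorname{car}\beta,\delta)$ with*
$$\partial\alpha=\beta,\qquad \mathbf M(T-[\alpha])<\varepsilon,\qquad \operatorname{Vol}(\alpha)\le\mathbf M(T)+\varepsilon .$$

**Corollary 1.1.** *Let $X$ be complete. Conclusions (i) and (ii) hold for every $T\in\mathbf I_k(X)$ in the following cases:*

* *$k$ is arbitrary, and $X$ is a Banach space, a space with a conical geodesic bicombing, or a CAT($\kappa$) space;*
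* *$k\le2$, and $X$ is Lipschitz $(k-1)$-connected.*

*Conclusion (i) also holds for all $k$ if $X$ is locally CAT($\kappa$), is a Lipschitz neighborhood retract of a Banach space, or is locally compact with local property L.*

This contains Stadler's two theorems and, for complete spaces, Goldhirsch's. For $k\ge3$ it complements the finite-dimensional result of [BWY].

The main tool says that Lipschitz connected spaces distort filling volumes at most logarithmically.

**Theorem B.** *Let $m\ge1$ and $n=m+1$. Let $X$ be a closed subset of a Banach space $E$, and let $A\subset X$ satisfy (L$_m$). There are $C,\eta>0$, depending only on $m,c,r_0$, with the following property. Let $V,F>0$ satisfy*
$$\Phi:=F\log^n\!\big(e+V^{n/m}/F\big)\le\eta,$$
*and let $Z\in\mathbf I_m(X)$ bound an integral current of mass at most $F$ in $E$.*

*(a) If $\operatorname{spt}Z\subset A$ and $\mathbf M(Z)\le V$, then $Z=\partial S$ for some $S\in\mathbf I_n(X)$ with $\mathbf M(S)\le C\Phi$ and $\operatorname{spt}S\subset B(\operatorname{spt}Z,C\Phi^{1/n})$.*

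*(b) If $Z=[\beta]$ for a Lipschitz cycle $\beta$ in $A$ with $\operatorname{Vol}(\beta)\le V$, then $\beta=\partial\alpha$ for a Lipschitz chain $\alpha$ in $X$ with $\operatorname{Vol}(\alpha)\le C\Phi$ and $\operatorname{car}\alpha\subset B(\operatorname{car}\beta,C\Phi^{1/n})$.*

*If $X$ is Lipschitz $m$-connected, one can take $A=X$ and $\eta=\infty$.*

Every metric space embeds isometrically in a Banach space. By Wenger's isoperimetric inequality in Banach spaces [W], one can always take $F=C_mV^{n/m}$, and then $\Phi=C_m'V^{n/m}$. Hence **every complete Lipschitz $m$-connected space satisfies Euclidean isoperimetric inequalities up to dimension $m$**, both for currents and for Lipschitz chains. This answers Question 2.

**Theorem C.** *There are complete separable metric spaces $X_1,X_2$, both Lipschitz $m$-connected for every $m$, with the following properties.*

*(a) For every $k\ge3$, some compactly supported $T\in\mathbf I_k(X_1)$ is not an $\mathbf N$-limit of Lipschitz chains.*

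*(b) There are cycles $Z_j\in\mathbf I_2(X_2)$ with $\operatorname{diam}(\operatorname{spt}Z_j)\,\mathbf M(Z_j)\to0$ and $\inf_j\operatorname{Fillvol}_{X_2}(Z_j)>0$.*

Thus the answer to Question 1 is positive exactly for $k\le2$, and (C$_{k-1}$) cannot be dropped from Theorem A for any $k\ge3$. By Theorem B, the quasiconvex space $X_2$ gives a negative answer to Question 3.

**Sources of ideas.** The reduction of Theorem A to filling cycles that bound small currents, and the passage to the graph of a Lipschitz cycle, follow [St]. Density bounds via Ekeland's principle come from [AK, W]. Whitney-type discretizations of fillings are used in [BWY]. We replace their bounded-multiplicity covers by the ball-growing method of combinatorial optimization [GVY]. The counterexample uses Gromov's comparison of volume with bounded cohomology [Gr] and congruence covers of logarithmic systole, as in [BS].

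## 2. Standard facts

As usual, mass measures are assumed to be concentrated on $\sigma$-compact sets. Currents in a closed subset are identified with currents supported in it.

**Charts** [AK, §§4, 9]. An integer rectifiable $k$-current can be written as $T=\sum_i\theta_i(f_i)_\#[K_i]$. Here $\theta_i\in\mathbb Z$, the sets $K_i\subset\mathbb R^k$ are compact, the maps $f_i:K_i\to\operatorname{spt}T$ are bi-Lipschitz, and
$$\mathbf M(T)=\sum_i|\theta_i|\int_{K_i}\mathbf J(\operatorname{md}f_i).$$
Lipschitz chains satisfy $\mathbf M([\alpha])\le\operatorname{Vol}(\alpha)$. Integer rectifiable currents are complete in mass, and those whose boundary has finite mass are integral.

**Slicing** [AK, §5]. Let $T$ be integral and let $u$ be a $1$-Lipschitz function. For almost every $t$, the current $T'=T\llcorner\{u\le t\}$ is integral, and the slice $D=\partial T'-(\partial T)\llcorner\{u\le t\}$ has mass at most $\frac d{dt}\|T\|(\{u\le t\})$. Moreover,
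$$\|\partial T'\|+\|\partial(T-T')\|\le\|\partial T\|+2\|D\|.\tag{2.1}$$

**Banach spaces** [W]. An integral $m$-cycle $Z$, $m\ge1$, has a filling of mass at most $C_m\mathbf M(Z)^{(m+1)/m}$. If $Z$ lies in a ball, the filling can be taken in that ball, by radial retraction.

The cone $\mathsf C_pT$ with vertex $p$ over a boundedly supported integral current $T$ is additive in $T$. If $\operatorname{spt}T\subset B(p,r)$, the cone lies in $B(p,r)$ and has mass at most $Cr\,\mathbf M(T)$. Its boundary is $T-\mathsf C_p\partial T$ in positive dimension, and $T-T(1)[p]$ in dimension zero.

**Quasiminimizers.** Let $w:X\to[1,\infty]$ be Borel and put $\mathbf M_w(W)=\int w\,d\|W\|$. The integral fillings of a given cycle with finite $\mathbf M_w$ form a complete space for the metric $\mathbf M_w(W-W')$. Given one such filling $W_1$, Ekeland's principle [E] yields another, $W$, with $\mathbf M_w(W)\le\mathbf M_w(W_1)$ and
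$$\mathbf M_w(W)\le\mathbf M_w(W')+\tfrac12\mathbf M_w(W-W')$$
for all fillings $W'$. Taking $W'=W-W\llcorner B+Q$, with $Q$ integral, gives
$$\mathbf M_w(W\llcorner B)\le3\,\mathbf M_w(Q)\quad\text{whenever }\partial Q=\partial(W\llcorner B).\tag{2.2}$$

**Polyhedral models.** Let $\alpha$ be a Lipschitz $m$-chain. Glue one simplex for each distinct map among the simplices of $\alpha$ and their iterated faces. After two barycentric subdivisions this is a finite $m$-dimensional polyhedron $P\subset\mathbb R^N$. We get a Lipschitz map $f:P\to\operatorname{car}\alpha$ and a Lipschitz chain $\gamma$ in $P$ with $f_\#\gamma=\alpha$. The simplices of $\gamma$ and $\partial\gamma$ correspond bijectively to those of $\alpha$ and $\partial\alpha$.

A Lipschitz $m$-cycle in $P$ that induces the zero current bounds a Lipschitz chain in $P$, necessarily of volume zero [St, Lemma 2.1]. Indeed, it is Lipschitz homologous to a simplicial cycle. The homology induces the zero current because $\dim P=m$, so this simplicial cycle is zero.

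## 3. Proof of Theorem B

We first fill a cycle by an infinite chain of abstract simplices with vertices in its support. In the next proposition, constants depend only on $m$.

**Proposition 3.1.** *Let $Z\ne0$ be an integral $m$-cycle in a Banach space $E$ with $\mathbf M(Z)\le V$, bounding an integral current of mass at most $F$. There are a countable set $I$, maps $q:I\to\operatorname{spt}Z$ and $r:I\to(0,C\Phi^{1/n}]$, sets of tuples $\mathcal N_l\subset I^{l+1}$ $(0\le l\le n)$ closed under taking faces, and a function $\theta:\mathcal N_n\to\mathbb Z$ with the following properties. Write $r_\sigma$ for the maximum of $r$ on a tuple $\sigma$.*

1. *The set $\{r\ge t\}$ is finite for each $t>0$. If $p,p'$ occur in a common tuple, then $r(p)\le2r(p')$ and $|q(p)-q(p')|\le Cr(p)$.*
2. *The locally finite chain $\sum\theta(\sigma)\sigma$ has zero boundary, and $\sum|\theta(\sigma)|r_\sigma^n\le C\Phi$.*
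3. *Let $\varphi_\sigma:\Delta^l\to E$, for $\sigma\in\mathcal N_l$, be maps compatible with faces, with $\varphi_p=q(p)$ and $\sup_\sigma\operatorname{Lip}(\varphi_\sigma)/r_\sigma<\infty$. Then $\partial\sum\theta(\sigma)[\varphi_\sigma]=Z$.*

*Proof.* **Step 1: a filling with a lower density bound.** Identify $E$ with $E\times\{0\}$ in $E\times\mathbb R$, with the maximum norm. Put
$$R=\max\{V^{1/m},F^{1/n}\},\quad h=F/R^m,\quad \delta=d(\cdot,\operatorname{spt}Z),\quad w=\log^n(e+R/\delta).$$
Note that $\Phi\le F\log^n(e+R^n/F)\le CR^n$.

Fill $Z$ by the cylinder of height $h$ over $Z$, together with a copy of the given filling at height $h$. The part of the cylinder between heights $2^{-i-1}h$ and $2^{-i}h$ has mass at most $C2^{-i}F$, and there $w\le(i+2)^n\log^n(e+R/h)$. Since $R/h=R^n/F$, this filling has $\mathbf M_w\le C\Phi$.

We obtain a filling $W$ of $Z$ that satisfies (2.2) and $\mathbf M(W)\le\mathbf M_w(W)\le C\Phi$. In particular, $\|W\|$ is concentrated on $Y=\operatorname{spt}W\setminus\operatorname{spt}Z$.

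Let $y\in Y$ and $f(t)=\|W\|(B(y,t))$. On $B(y,\delta(y)/2)$ the weight varies by a bounded factor. Fill the slice inside $B(y,t)$ and apply (2.2). This gives $f\le C(f')^{n/m}$ for almost every $t<\delta(y)/2$. As $f>0$, integration yields
$$\|W\|(B(y,t))\ge t^n/C\qquad(0<t\le\delta(y)/2).\tag{3.1}$$

For $j\in\mathbb Z$ put
$$r_j=2^{-j}R,\qquad \lambda_j=\log(e+2^j),\qquad Y_j=\{y\in Y:8r_j\le\delta(y)<16r_j\}.$$
Let $I_j$ be a maximal $r_j$-separated subset of $Y_j$. By (3.1), its cardinality $N_j$ is at most $C\Phi/r_j^n\le C2^{jn}$. Hence $\log(N_j+1)\le C\lambda_j$, and $Y_j$ is empty unless $r_j\le C\Phi^{1/n}$.

Let $I=\bigcup I_j$, enumerated by increasing $j$. For $p\in I_j$ put $r(p)=r_j$, and choose $q(p)\in\operatorname{spt}Z$ within $16r_j$ of $p$. Let $\mathcal N_l$ consist of the tuples for which the balls $B(p_i,2r(p_i))$ have a common point. On $B(p,2r_j)$ we have $6r_j\le\delta<18r_j$. This gives (1), and shows that the ball meets only the layers $Y_{j-1},Y_j,Y_{j+1}$.

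**Step 2: partitions.** Let $(T_a)$ be a family of integral currents of the same positive dimension, supported in $\operatorname{spt}W$, with $\|\partial T_a\|(Y)=0$. Assume that each $Y_j$ meets only finitely many of their supports.

We claim that there is a Borel partition $(U_p)_{p\in I}$ of $Y$, with $U_p\subset B(p,2r(p))$, such that all $T_a\llcorner U_p$ are integral and the measures $\mu=\sum_a\|T_a\|$ and $\mu'=\sum_{a,p}\|\partial(T_a\llcorner U_p)\|$ satisfy
$$\mu'(Y_j)\le C\,\frac{\lambda_j}{r_j}\sum_{|i-j|\le2}\mu(Y_i).\tag{3.2}$$

Put $\mu_j=\mu(Y_{j-1}\cup Y_j\cup Y_{j+1})$ and treat the points $p\in I$ in order. Let $p\in I_j$, and let $O$ be the part of $Y$ not yet assigned. We set $U_p=O\cap B(p,t_p)$ for some $t_p\in(r_j,2r_j)$. If $\mu_j=0$, any $t_p$ will do. Otherwise let
$$f(t)=\mu(O\cap B(p,t))+\mu_j/N_j .$$
Since $f(2r_j)/f(r_j)\le N_j+1$, we have $f'\le r_j^{-1}\log(N_j+1)f$ on a subset of $(r_j,2r_j)$ of positive measure. So we can choose $t_p$ such that all $T_a\llcorner U_p$ are integral and the slices of the currents $T_a\llcorner O$ have total mass at most
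$$C\lambda_jr_j^{-1}\big(\mu(U_p)+\mu_j/N_j\big).$$
The sum of these bounds over $p\in I_j$ is at most $2C\lambda_jr_j^{-1}\mu_j$. By repeated use of (2.1), $\mu'$ is bounded on $Y$ by twice the sum of the mass measures of all slices. This proves (3.2). The sets $U_p$ cover $Y$ because $t_p>r(p)$.

**Step 3: iterated slicing.** Define
$$W_{p_0}=W\llcorner U^0_{p_0},\qquad W_{p_0\dots p_l}=(\partial W_{p_0\dots p_{l-1}})\llcorner U^l_{p_l}\quad(1\le l\le n).$$
The partition $U^0$ is given by Step 2 for the single current $W$. For $0<l<n$, the partition $U^l$ is given by Step 2 for the family $(\partial W_{p_0\dots p_{l-1}})$. Finally $U^n=U^0$.

For $\sigma\in I^{l+1}$, the current $W_\sigma$ is integral of dimension $n-l$. It is supported in $\bigcap_iB(p_i,2r(p_i))$, so it vanishes unless $\sigma\in\mathcal N_l$. For $\sigma\in\mathcal N_n$ put $\theta(\sigma)=W_\sigma(1)\in\mathbb Z$.

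Iterating (3.2) gives
$$\sum_{\sigma\in\mathcal N_l}\|W_\sigma\|(Y_j)\le C(\lambda_j/r_j)^l\sum_{|i-j|\le2l}\|W\|(Y_i).$$
On the layers on the right we have $\lambda_j^l\le Cw$. Therefore
$$\sum_{\sigma\in\mathcal N_l}r_\sigma^l\,\mathbf M(W_\sigma)\le C\,\mathbf M_w(W)\le C\Phi\qquad(0\le l\le n).\tag{3.3}$$

With the other indices fixed, we also have
$$\sum_{p_i}W_{p_0\dots p_l}=0\qquad(0\le i<l).\tag{3.4}$$
These sums are finite. For $i=0$ the identity holds because $\partial W$ vanishes near each ball $B(p,2r(p))$. For $i>0$ it follows from $\partial\partial=0$. In addition,
$$\sum_{p_n}\theta(p_0,\dots,p_n)=(\partial W_{p_0\dots p_{n-1}})(1)=0.$$
So the sum of $\theta$ over any one index is zero. Together with (3.3), this proves (2).

**Step 4: the boundary.** Let $a_\sigma$ be the affine simplex with vertex tuple $\sigma$. For $0\le l\le n$ set
$$A_l=\sum_{\sigma\in\mathcal N_l}\mathsf C_{p_0}\cdots\mathsf C_{p_{l-1}}W_\sigma,\qquad B_l=\sum_{\sigma\in\mathcal N_l}\mathsf C_{p_0}\cdots\mathsf C_{p_l}W_\sigma,$$
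and let $A_{n+1}=\sum\theta(\sigma)[a_\sigma]$. Thus $A_0=W$. For $l<n$,
$$\partial(\mathsf C_{p_0}\cdots\mathsf C_{p_l}W_\sigma)=\sum_{i=0}^l(-1)^i\mathsf C_{p_0}\cdots\widehat{\mathsf C_{p_i}}\cdots\mathsf C_{p_l}W_\sigma+(-1)^{l+1}\mathsf C_{p_0}\cdots\mathsf C_{p_l}\partial W_\sigma .$$
For $l=n$ the last term is replaced by $(-1)^{n+1}\theta(\sigma)[a_\sigma]$.

By (3.3), all these terms are absolutely summable in mass. By (3.4), the terms with $i<l$ cancel on summing over $\sigma$. Hence $\partial B_l=(-1)^l(A_l-A_{l+1})$, and so $\partial A_{n+1}=\partial W=Z$.

Now let $(\varphi_\sigma)$ be as in (3). Let $\Pi_\sigma$ be the current of the straight-line homotopy from $a_\sigma$ to $\varphi_\sigma$. Its mass is $O(r_\sigma^{l+1})$ for $\sigma\in\mathcal N_l$, and
$$[\varphi_\sigma]-[a_\sigma]=\partial\Pi_\sigma+\Pi_{\partial\sigma}.$$
By (2), the sum $\sum\theta(\sigma)\Pi_{\partial\sigma}$ converges absolutely, face by face, and vanishes. So $\sum\theta(\sigma)[\varphi_\sigma]-A_{n+1}$ is a boundary. This proves (3). ∎

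**Proof of Theorem B(a).** Assume $Z\neq0$ and apply Proposition 3.1. Construct $Cr_\sigma$-Lipschitz maps $\varphi_\sigma:\Delta^l\to X$ by induction on $l\le n$, using (L$_m$) to extend from $\partial\Delta^l$. All vertices lie in $A$ and $r_\sigma\le C\Phi^{1/n}$, so this is possible if $\eta$ is small. No smallness is needed if $X$ is Lipschitz $m$-connected. The current $S=\sum\theta(\sigma)[\varphi_\sigma]$ has the required properties. ∎

**Proof of Theorem B(b).** Assume $\beta\ne0$ and write $\beta=f_\#\gamma$ with a polyhedral model $P\subset\mathbb R^N$. In $X\times\ell_\infty^N$, with the maximum metric, the set $A\times\ell_\infty^N$ satisfies (L$_m$) with unchanged constants.

For $s>0$, the map $g(u)=(f(u),su)$ is bi-Lipschitz from $P$ onto a set $\Sigma$. As $s\to0$ we have $\operatorname{Vol}(g_\#\gamma)\to\operatorname{Vol}(\beta)$ by dominated convergence. The straight-line homotopy from $(f,0)$ to $g$ has mass $O(s)$. Fix $s$ so small that $Z'=[g_\#\gamma]$ has mass at most $2V$ and has a filling of mass at most $2F$ in $E\times\ell^N_\infty$. Apply Proposition 3.1 to $Z'$. All points $q(p)$ then lie in $\Sigma$.

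Fix a Lipschitz retraction $\varrho$ from a neighborhood of $P$ onto $P$. Let $t>0$ be small, and call $p\in I$ *small* if $r(p)<t$. If all entries of $\sigma$ are small, let $\varphi_\sigma$ be the image under $g\circ\varrho$ of the affine simplex with vertices $g^{-1}(q(p_i))$. Define the remaining $\varphi_\sigma$ inductively by (L$_m$).

If $\sigma$ has no small entry, then $\operatorname{Lip}(\varphi_\sigma)\le Cr_\sigma$ as before. Otherwise $r_\sigma\le2t$ and $\operatorname{Lip}(\varphi_\sigma)\le C'r_\sigma$, where $C'$ depends on $g$ and $\varrho$ but not on $t$. In particular, the construction is possible for small $t$.

Let $\alpha'$ be the sum of $\theta(\sigma)\varphi_\sigma$ over the finitely many $\sigma\in\mathcal N_n$ whose entries are not all small. The omitted simplices map into the $m$-dimensional set $\Sigma$, so they induce zero currents. Thus $[\partial\alpha']=Z'$ by (3). By (2), every face with a non-small entry cancels in $\partial\alpha'$.

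Hence $\partial\alpha'-g_\#\gamma$ is a Lipschitz cycle in $\Sigma$ with zero current. It equals $\partial\zeta$ for a chain $\zeta$ in $\Sigma$ of volume zero. Let $\alpha$ be the projection of $\alpha'-\zeta$ to $X$. Then $\partial\alpha=\beta$ and
$$\operatorname{Vol}(\alpha)\le C\Phi+C(C')^n\sum_{r_\sigma\le2t}|\theta(\sigma)|r_\sigma^n .$$
The last term tends to zero with $t$. The carrier of $\alpha$ lies within $C\Phi^{1/n}+O(t)$ of $\operatorname{car}\beta$. Taking $t$ small completes the proof. ∎

## 4. Proof of Theorem A

**Lemma 4.1.** *Let $T\in\mathbf I_k(X)$, and suppose that $\operatorname{spt}T$ satisfies (L$_{k-1}$). For $\tau,\delta>0$ there is a Lipschitz chain $\alpha$ in $B(\operatorname{spt}T,\delta)$ with $\mathbf M(T-[\alpha])<\tau$ and $\operatorname{Vol}(\alpha)\le\mathbf M(T)+\tau$.*

*Proof.* Keep finitely many charts $f_i:K_i\to X$, discarding mass less than $\tau/2$. Each $f_i$ has a Lipschitz extension to a neighborhood of $K_i$ by the usual Whitney construction (cf. [JLS]). Namely, triangulate $\mathbb R^k\setminus K_i$ by simplices of bounded shape whose size is comparable to their distance from $K_i$. Send each vertex to the image of a nearest point of $K_i$, and extend over the simplices near $K_i$ by (L$_{k-1}$).

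Let $Q_i$ be the union of the cubes of a fine grid that meet $K_i$. The measure of $Q_i\setminus K_i$ tends to zero with the mesh. Triangulate $Q_i$ and take $\alpha=\sum\theta_i(f_i)_\#Q_i$. ∎

The point of the next lemma is that its conclusion does not involve $c_0$.

**Lemma 4.2.** *Let $S\in\mathbf I_k(X)$. Suppose that, for some $c_0$ and all small $t$, every $t$-separated subset of $\operatorname{spt}S$ has at most $c_0t^{-k}$ points. For every $\rho>0$ there is a finite decomposition $S=\sum S_i$ into integral currents, with points $x_i\in\operatorname{spt}S$ and radii $0<t_i\le\rho$, such that $\operatorname{spt}S_i\subset\operatorname{spt}S\cap B(x_i,2t_i)$ and*
$$\sum_it_i\,\mathbf M(\partial S_i)\le\rho\,\mathbf M(\partial S)+2^{k+3}\,\mathbf M(S).$$

*Proof.* Assume $S\ne0$. Put $\mu=\|S\|$, $\Lambda=2^{k+1}$ and $\rho_j=2^{-j}\rho$. Choose $J$ so large that the maximal cardinality $N$ of a $\rho_J$-separated subset of $\operatorname{spt}S$ satisfies $N+1<\Lambda^J$. Put $a=\mathbf M(S)/N$.

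Start with $O=\operatorname{spt}S$ and run stages $j=1,\dots,J$. In stage $j$, repeat the following step as long as some $x\in O$ satisfies
$$\mu(O\cap B(x,2\rho_j))+a\le\Lambda\big(\mu(O\cap B(x,\rho_j))+a\big).$$
Set $x_i=x$ and $t_i=\rho_j$. Choose $s\in(\rho_j,2\rho_j)$ such that $S_i=S\llcorner(O\cap B(x,s))$ is integral and the slice $D_i$ of $S\llcorner O$ satisfies
$$t_i\,\mathbf M(D_i)\le\mu(O\cap B(x,2\rho_j))\le\Lambda(\mathbf M(S_i)+a).$$
Then remove $B(x,s)$ from $O$. The centers are $\rho_J$-separated, so there are at most $N$ steps in all.

Let $O_j$ be the set left after stage $j$. Suppose $x\in O_J$. Put $f_0=(N+1)a$ and $f_j=\mu(O_j\cap B(x,\rho_j))+a$ for $j\ge1$. Then
$$f_{j-1}\ge\mu(O_j\cap B(x,2\rho_j))+a>\Lambda f_j .$$
This gives $N+1>\Lambda^J$, a contradiction. Hence $O_J=\emptyset$ and $S=\sum S_i$.

Let $R_i=S-S_1-\dots-S_i$ and $t_0=\rho$. The $t_i$ are non-increasing, so (2.1) gives
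$$t_i\mathbf M(\partial S_i)+t_i\mathbf M(\partial R_i)\le t_{i-1}\mathbf M(\partial R_{i-1})+2t_i\mathbf M(D_i).$$
Sum over $i$ and use $\sum t_i\mathbf M(D_i)\le2\Lambda\,\mathbf M(S)$. ∎

**Lemma 4.3.** *If $A$ satisfies (L$_1$), then the assertion of (C$_m$) holds for $j=1$, with suitable constants.*

*Proof.* Subdividing or reversing edges changes a $1$-cycle by the boundary of a zero-volume chain in its carrier. So it suffices to treat a closed curve of length $\lambda$ in $B(x,r)$. We use Theorem B(b) on a neighborhood of $A$.

If $\lambda\le r$, the curve has a filling in $B(x,Cr)$ of volume at most $C\lambda^2+\varepsilon$. Otherwise, cut it into at most $2\lambda/r$ arcs of length at most $r$, and join their endpoints to $x$ by (L$_0$). Each resulting loop has length at most $Cr$ and has a filling in $B(x,Cr)$ of volume at most $Cr^2$. ∎

From now on, every point of $X$ is $k$-regular. We prove the next proposition together with Theorem A(ii), by induction on $k$.

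**Proposition 4.4.** *Let $A$ be $k$-regular. There are $C,\eta>0$ with the following property. Let $\beta$ be a Lipschitz $(k-1)$-cycle in $A$ such that $[\beta]$ bounds a current in $\mathbf I_k(X)$ of mass less than $\tau\le\eta$. Then $\beta$ bounds a Lipschitz chain in $B(\operatorname{car}\beta,C\tau^{1/k})$ of volume at most $C\tau$.*

*Proof.* Assume $\beta\ne0$. For $k=1$ write $\beta=\sum_i(q_i-p_i)$. Every $1$-Lipschitz function $u$ satisfies $\sum(u(q_i)-u(p_i))\le\tau$. By Kantorovich duality and Birkhoff's theorem, we can reorder the $q_i$ so that $\sum d(p_i,q_i)\le\tau$. Now join $p_i$ to $q_i$ by (L$_0$).

Let $k\ge2$, and fix $t>0$ such that $A'=B(A,3t)$ is $k$-regular. By Theorem B(a), there is $\eta'>0$ such that integral $(k-1)$-cycles in $A'$ of mass at most $\eta'$ satisfy a Euclidean isoperimetric inequality in $X$. We require $\eta\le(\eta')^{k/(k-1)}$. Let $S\in\mathbf I_k(X)$ be a filling of $[\beta]$ with $\mathbf M(S)<\tau$ that satisfies (2.2) for $w=1$.

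*The support of $S$.* Let $x\in\operatorname{spt}S$ with $0<d_x:=d(x,\operatorname{car}\beta)\le t$, and put $f(r)=\|S\|(B(x,r))$. For almost every $r<d_x$ we have $f\le C(f')^{k/(k-1)}$. If the slice has mass at most $\eta'$, this follows from (2.2). Otherwise it follows from $f'>\eta'$ and $f\le\eta$. Hence
$$\|S\|(B(x,r))\ge r^k/C\qquad(r\le d_x),\tag{4.1}$$
and in particular $d_x\le C\tau^{1/k}$.

For small $\eta$, the support of $S$ therefore avoids $\{t/2\le d(\cdot,\operatorname{car}\beta)\le t\}$. The part of $S$ beyond this shell is a cycle, and we discard it. Now $\operatorname{spt}S\subset B(\operatorname{car}\beta,C\tau^{1/k})$.

Consider an $r$-separated subset of $\operatorname{spt}S$, with $r$ small. By (4.1), $O(r^{-k})$ of its points are farther than $r/3$ from $\operatorname{car}\beta$. Nearest points to the others form an $r/3$-separated subset of $\operatorname{car}\beta$, so there are $O(r^{1-k})$ of them. Thus $\operatorname{spt}S$ is compact and Lemma 4.2 applies. For small $\rho\le\tau^{1/k}$ it gives a finite decomposition $S=\sum S_i$ with
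$$\sum t_i\,\mathbf M(\partial S_i)\le C\tau .$$

*Filling the pieces.* Fix this decomposition and let $0<\varepsilon<1$. Apply Theorem A(ii) in dimension $k-1$ to $\partial S_i$, with prescribed boundary zero. We get Lipschitz cycles $\beta_i$ in $B(x_i,3t_i)\subset A'$ with
$$\mathbf M(\partial S_i-[\beta_i])<\varepsilon,\qquad\operatorname{Vol}(\beta_i)\le\mathbf M(\partial S_i)+\varepsilon.$$
By (C$_{k-1}$), or by Lemma 4.3 if $k=2$, we have $\beta_i=\partial\alpha_i$ for chains $\alpha_i$ in $B(x_i,Ct_i)$. For small $\varepsilon$ they satisfy $\sum\operatorname{Vol}(\alpha_i)\le C\tau$.

It remains to fill $\beta'=\beta-\sum\beta_i$. This cycle lies in $A'$, and its volume is bounded by some $V$ independent of $\varepsilon$. Its current is $\sum(\partial S_i-[\beta_i])$, whose mass tends to zero with $\varepsilon$. So in a Banach space containing $X$, the current $[\beta']$ has fillings of mass at most $F$, with $F\to0$.

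For fixed $V$ we have $\Phi\to0$ as $F\to0$. By Theorem B(b), for small $\varepsilon$ the cycle $\beta'$ bounds a chain $\alpha'$ in $B(\operatorname{car}\beta',\tau^{1/k})$ of volume at most $\tau$. Then $\alpha'+\sum\alpha_i$ is the required chain. ∎

**Proof of Theorem A(ii).** Decrease $\delta$ so that $A=B(\operatorname{spt}T\cup\operatorname{car}\beta,\delta/2)$ is $k$-regular. Lemma 4.1 gives a chain $\alpha_0$ in $A$ with error $\tau$. The current $T-[\alpha_0]$ fills $[\beta-\partial\alpha_0]$ and has mass less than $\tau$. By Proposition 4.4, $\beta-\partial\alpha_0=\partial\alpha_1$ for a chain $\alpha_1$ in $B(A,C\tau^{1/k})$ of volume at most $C\tau$. Take $\alpha=\alpha_0+\alpha_1$ with $\tau$ small. This also completes the induction. ∎

**Proof of Theorem A(i).** We first reduce to compact support. Let $T_0=T$ and $\varepsilon>0$. Given $T_{i-1}$, choose a finite set $F_i$ such that the complement of $B(F_i,2^{-i})$ has measure less than $\varepsilon4^{-i}$ for $\|T_{i-1}\|+\|\partial T_{i-1}\|$. By slicing, there is $t\in(2^{-i},2^{1-i})$ such that $T_i=T_{i-1}\llcorner B(F_i,t)$ is integral and $\mathbf N(T_{i-1}-T_i)\le2^{1-i}\varepsilon$.

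The $T_i$ converge to an integral current within $\mathbf N$-distance $2\varepsilon$ of $T$. Its support is totally bounded. By a diagonal argument, we may therefore assume that $\operatorname{spt}T$ is compact.

For $k=1$, apply (ii) with the point chain inducing $\partial T$. For $k\ge2$, apply (ii) to $\partial T$. This gives Lipschitz cycles $\beta_i$ in $B(\operatorname{spt}T,1/i)$ with $\mathbf M(\partial T-[\beta_i])\to0$ and $\operatorname{Vol}(\beta_i)\to\mathbf M(\partial T)$.

By Theorem B(a), for large $i$ we have $\partial T-[\beta_i]=\partial W_i$, where $\mathbf M(W_i)\to0$ and $W_i$ lies in a $k$-regular neighborhood of $\operatorname{spt}T$. Apply (ii) to $T-W_i$, with boundary $\beta_i$ and error $1/i$. Since $\mathbf M([\alpha_i])\le\operatorname{Vol}(\alpha_i)$, the resulting chains $\alpha_i$ have all the required properties. ∎

**Proof of Corollary 1.1.** The case $k\le2$ is immediate. Suppose now that each ball $B(x,r)$ with $x\in B(A,r_0)$ and $r\le r_0$ admits a homotopy $H$ in $X$ from the constant map $x$ to the inclusion, with
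$$d(H(t,y),H(t',y'))\le cr|t-t'|+c\,d(y,y').$$
Then $A$ is $k$-regular for all $k$. To get (L$_m$), extend a sphere by $H$ on an annulus and by a constant inside. To get (C$_m$), use the prism chain of $H$ over $\beta$, and fill the remaining constant cycle by constant simplices. The metric differential of $(t,u)\mapsto H(t,\sigma(u))$ in a direction $(a,v)$ is at most $cr|a|+c\operatorname{md}\sigma(v)$. So the prism has volume at most $Cr\operatorname{Vol}(\beta)$.

Contraction along a conical bicombing, or along geodesics in small CAT($\kappa$) balls, gives such homotopies with $A=X$. In a locally CAT($\kappa$) space it gives them near each point. In the last two cases, each point has a neighborhood $U$, isometrically embedded in a Banach space, such that the inclusion $U\to X$ has a Lipschitz extension to a neighborhood of $U$. Compose straight-line contractions with this extension. ∎

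## 5. Proof of Theorem C

We construct $2$-cycles that shrink to a point and all carry unit flux for a $2$-form with bounded differential. They are joined by chains of finite total mass. An integral current can thus carry the flux into the limit point, whereas a Lipschitz chain cannot.

### 5.1. A compact space with a cochain

In this subsection, chains are finite integer combinations of tuples of points, with the usual boundary. We write $|c|_1$ for the sum of the absolute values of the coefficients, and $\delta\omega=\omega\circ\partial$. Put $r_j=2^{-j/3}$.

**Lemma 5.1.** *There is a compact metric space $K$ consisting of a point $o$ and of finite levels indexed by $j\ge j_0$, with level $j$ contained in $B(o,r_j)$. It carries a bounded alternating function $\omega:K^3\to\mathbb R$, $2$-cycles $z_j$ and $3$-chains $b_j$ such that:*

1. *$|\delta\omega(\sigma)|\le C\operatorname{diam}(\sigma)^3$ for all $\sigma\in K^4$;*
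2. *$\omega(z_j)=1$ and $\partial b_j=z_j-z_{j+1}$;*
3. *$|z_j|_1\le C2^j$ and $|b_j|_1\le Cj2^j$, and the tuples in $z_j$ and $b_j$ lie in levels $j,j+1$ and have diameter at most $Cr_j/j$.*

*Proof.* **Groups.** Let $\Gamma=\langle a,b\mid a^2,b^3,(ab)^7\rangle$, a perfect cocompact Fuchsian group. The reflection representation of the $(2,3,7)$ Coxeter group has entries in $\mathbb Z[2\cos(\pi/7)]$, which has rank $3$. So $\Gamma\subset GL_9(\mathbb Z)$. Let
$$G=(\Gamma\times\Gamma)\rtimes\mathbb Z/2\subset GL_{18}(\mathbb Z),$$
where $\mathbb Z/2$ exchanges the factors. Put $\iota_1(\gamma)=(\gamma,1)$ and $\iota_2(\gamma)=(\gamma,\gamma)$.

The group $G$ acts on $\mathbb H^2\times\mathbb H^2$. Fix $\xi\in\mathbb H^2$. Let $\mathsf A(g_0,g_1,g_2)$ be the sum of the signed areas of the two geodesic triangles spanned by the projections of the points $g_i(\xi,\xi)$. This is a bounded, alternating, left-invariant cocycle. With $\mathsf a=\iota_1^*\mathsf A$ we have $\iota_2^*\mathsf A=2\mathsf a$.

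We compute group homology using tuples modulo left translation. The fundamental class of a surface subgroup gives a $2$-cycle $z$ of $\Gamma$ with $\mathsf a(z)\ne0$. Since $H_1(\Gamma)=0$, the Künneth formula gives $H_2(\Gamma\times\Gamma)=H_2(\Gamma)\oplus H_2(\Gamma)$. The inclusions of the two factors are conjugate in $G$, so they agree on homology. Hence there is a $3$-chain $w$ of $G$ with
$$\iota_2z-2\,\iota_1z=\partial w.\tag{5.1}$$

**Finite quotients.** Choose finite symmetric generating sets such that $\iota_1,\iota_2$ send generators to generators. Matrix entries grow at most exponentially in the word length. So there is an integer $B\ge1$ such that, for all $\ell\ge1$, no $g\in G\setminus\{1\}$ with $|g|\le4\ell$ is congruent to $1$ modulo $2^{B\ell}$.

Put $\ell_j=\lceil j/(648B)\rceil$, and let $H_j$ be the image of $G$ modulo $2^{B\ell_j}$. Then $\ell_j\le\ell_{j+1}\le2\ell_j$. Since $|GL_{18}(\mathbb Z/2^a)|=2^{324(a-1)}|GL_{18}(\mathbb Z/2)|$, there is a positive integer $N$ such that $|H_j||H_{j+1}|$ divides $N2^j$ for all $j$.

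Fix representatives of the tuples in $z$ and $w$. Choose $j_0\ge1$ so that all their entries have length at most $\ell_{j_0}$.

**A graph.** Let $\Gamma$ act on the right of $A_j=H_j\times H_{j+1}$ by $(h,h')\gamma=(h\,\iota_1\gamma,\;h'\iota_2\gamma)$. For $j\ge j_0$, level $j$ is the disjoint union of $H_j$ and the collar $D_j=A_j\times\{1,\dots,10\ell_j\}$. The edges are:

* the right Cayley edges of $H_j$;
* $(u,t)\sim(u,t+1)$ in $D_j$, and $(u,t)\sim(u\gamma,t)$ for generators $\gamma$;
* $((h,h'),1)\sim h\in H_j$ and $((h,h'),10\ell_j)\sim h'\in H_{j+1}$.

Put $U_i=D_{i-1}\cup H_i\cup D_i$, with $D_{j_0-1}=\emptyset$. The coordinate projection $\pi_i:U_i\to H_i$ sends adjacent vertices to adjacent or equal ones.

A *patch* is a combinatorial ball of radius $\ell_j$ about a vertex of level $j$. The combinatorial distance from $H_i$ to $H_{i+1}$ is $10\ell_i+1$. So every patch lies in some $U_i$.

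**The cochain.** Suppose that $p_0,p_1,p_2$ lie in a patch contained in $U_i$. Write $\pi_i(p_s)=hg_s$ with $h\in H_i$ and $g_s\in G$, $|g_s|\le\ell_i$. Set
$$\omega(p_0,p_1,p_2)=2^{-i}\mathsf A(g_0,g_1,g_2).$$
Set $\omega=0$ on triples that lie in no patch, including those containing $o$.

We check that $\omega$ is well defined. First fix $i$. If $hg_s=h'g_s'$ for all $s$, the elements $g_sg_s'^{-1}$ have length at most $2\ell_i$ and have the same image in $H_i$. So they coincide, and left invariance gives the same value.

Next suppose that the triple lies in a patch in $U_i$ and also in a patch in $U_{i+1}$. Then it lies in $D_i$. Since $2\ell_i+2\ell_{i+1}<10\ell_i$, it cannot be that the first patch meets $H_i$ and the second meets $H_{i+1}$. So one of the patches lies in $D_i$, and $p_s=(u\gamma_s,t_s)$ with $|\gamma_s|\le\ell_i$. Both definitions then give $2^{-i}\mathsf a(\gamma_0,\gamma_1,\gamma_2)$, because $\iota_2^*\mathsf A=2\mathsf a$.

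Thus $\omega$ is alternating, and $\delta\omega=0$ on quadruples in a patch. Also $|\omega|\le C2^{-j}$ on triples that contain a vertex of level $j$.

**The metric.** Give an edge the length $r_j/\ell_j$, where $j$ is the smaller level of its endpoints. Join $o$ to each vertex of level $j$ by an edge of length $r_j$. Let $K$ be the vertex set, including $o$, with the path metric.

The patch about a vertex $p$ of level $j$ contains only vertices of level at most $j+1$. A path from $p$ that leaves this patch therefore has length at least $\ell_jr_{j+1}/\ell_{j+1}\ge r_j/4$. In particular all distances are positive, and $K$ is compact.

If $\delta\omega(\sigma)\ne0$, then $\operatorname{diam}\sigma\ge r_j/4$ for every level $j$ occurring in $\sigma$. Since $2^{-j}=r_j^3$, each face of $\sigma$ has $|\omega|\le C\operatorname{diam}(\sigma)^3$. This proves (1).

**The chains.** For a finite set $A$ with a right action of $\Gamma$ or $G$, the formula
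$$\operatorname{av}_A(g_0,\dots,g_l)=|A|^{-1}\sum_{u\in A}(ug_0,\dots,ug_l)$$
defines a chain map with rational coefficients. By the choice of $N$, the chains
$$z_j=N2^j\operatorname{av}_{H_j}(\iota_1z),\qquad c_j=N2^j\operatorname{av}_{A_j}(z),\qquad w_j=N2^j\operatorname{av}_{H_{j+1}}(w)$$
have integer coefficients. Their norms $|\cdot|_1$ are at most $C2^j$.

The projection $A_j\to H_j$ sends $c_j$ to $z_j$. By (5.1), the projection $A_j\to H_{j+1}$ sends it to $z_{j+1}+\partial w_j$. Interpolate between these two projections by the maps $u\mapsto(u,t)$, $1\le t\le10\ell_j$. Add $w_j$ to the $10\ell_j+1$ suitably oriented prisms over $c_j$ between consecutive maps. This gives $b_j$ with $\partial b_j=z_j-z_{j+1}$.

The entries of each tuple are joined by boundedly many edges within levels $j,j+1$. Since $\ell_j$ is comparable to $j$, (3) follows. Finally, $\omega(z_j)=N\mathsf a(z)$ for all $j$. Dividing $\omega$ by this number gives (2). ∎

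### 5.2. A Lipschitz connected space

Let $K$ be a countable compact subset of a separable Banach space $E$. Write $|x|$ for the norm of $\ell^1(K)$ and $\mathbf 1_p$ for its basis vectors. In $E\times\ell^1(K)$, with the sum norm, define
$$X(K)=\big\{(y,x):\ x\ge0,\ \ d(y,K)\le|x|,\ \ |y-p|\le|x|\text{ whenever }x_p>0\big\}.$$
The set $X=X(K)$ is closed. Let $X^+$ be its subset where $x\ne0$. The complement of $X^+$ is the countable set $K\times\{0\}$.

**Lemma 5.2.** *Let $D\subset\mathbb R^N$ be closed and nonempty, and let $L>0$. Every $L$-Lipschitz map $f:D\to X$ has a $C_NL$-Lipschitz extension $\mathbb R^N\to X$ that sends $\mathbb R^N\setminus D$ into $X^+$. In particular, $X$ is Lipschitz $m$-connected for all $m$.*

*Proof.* Write $f=(y,x)$ and $d(u)=d(u,D)$. Take a Whitney partition of unity $(\phi_i)$ on $\mathbb R^N\setminus D$. It has bounded overlap and satisfies $|\nabla\phi_i|\le C/d$. There are points $a_i\in D$ with $|u-a_i|\le C_0d(u)$ on the support of $\phi_i$. The usual extension $\bar f=(\bar y,\bar x)=\sum\phi_if(a_i)$ is $CL$-Lipschitz, with values in $E\times\ell^1(K)$.

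Choose $p_i\in K$ with $|y(a_i)-p_i|\le|x(a_i)|$, and put
$$\tilde x=\bar x+2C_0L\,d\sum_i\phi_i\mathbf 1_{p_i}.$$
Then $(\bar y,\tilde x)$ is a $C_NL$-Lipschitz extension of $f$, and $\tilde x\ne0$ off $D$.

Let $u\notin D$ and $\tilde x_p(u)>0$. There is $i$ with $\phi_i(u)>0$ and $|p-y(a_i)|\le|x(a_i)|$. Hence
$$|p-\bar y(u)|\le|\bar x(u)|+|f(a_i)-\bar f(u)|\le|\bar x(u)|+2C_0L\,d(u)=|\tilde x(u)|.$$
So the extension takes values in $X$. ∎

**Lemma 5.3.** *Let $d\ge0$, and let $\alpha$ be a Lipschitz $(3+d)$-chain in $X\times\mathbb R^d$. There are Lipschitz chains $\alpha'$ in $X^+\times\mathbb R^d$ with $\mathbf N([\alpha]-[\alpha'])$ arbitrarily small. If $\partial\alpha$ lies in $X^+\times\mathbb R^d$, one can keep $\partial\alpha'=\partial\alpha$.*

*Proof.* Write $\alpha=(f,g)_\#\gamma$ with a polyhedral model $P$, where $f:P\to X$ is $L$-Lipschitz and $L\ge1$. Let $\lambda$ be the sum of the images of Lebesgue measure under the simplices of $\gamma$ and $\partial\gamma$. We may assume that $F=f^{-1}(K\times\{0\})$ is nonempty. As $K$ is countable, there is a finite set $K_0\subset K$ such that $F_0=f^{-1}(K_0\times\{0\})$ is nonempty and $\lambda(F\setminus F_0)<\varepsilon$.

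For $t>0$ let $D_t=F_0\cup\{u\in P:d(u,F)\ge t\}$. Put $f_t=f$ on the second set. For $u\in F_0$ with $f(u)=(p,0)$, put $f_t(u)=(p,t\mathbf 1_p)$. If $t$ is less than all nonzero distances in $K_0$, this map is $3L$-Lipschitz. Extend it by Lemma 5.2 to $f_t:P\to X^+$, and put $\alpha'=(f_t,g)_\#\gamma$.

On $F_0$, both $(f,g)$ and $(f_t,g)$ take values in finitely many copies of $\mathbb R^d$. So $F_0$ contributes nothing to currents of dimension $2+d$ or $3+d$. Hence, for small $t$,
$$\mathbf N([\alpha]-[\alpha'])\le C\lambda(P\setminus D_t)<C\varepsilon,$$
with $C$ independent of $\varepsilon$ and $t$. If $\partial\alpha$ lies in $X^+\times\mathbb R^d$, then $f_t=f$ on $\operatorname{car}\partial\gamma$ for small $t$. ∎

### 5.3. The flux

Let $\omega:K^3\to\mathbb R$ be bounded and alternating, with $|\delta\omega|\le C\operatorname{diam}^3$. On $X^+$ put $\nu=x/|x|$. This map is Lipschitz on $\{|x|\ge s\}$ for each $s>0$. For an integral $2$-current $Z$ with compact support in $X^+$, define
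$$\hat\omega(Z)=\sum_{p_0,p_1,p_2}\omega(p_0,p_1,p_2)\,Z(\nu_{p_0},\nu_{p_1},\nu_{p_2}).$$
For an integer rectifiable $3$-current $T$ in $X$, define
$$\Omega(T)=\sum_{p_1,p_2,p_3}T(g_{p_1p_2p_3},x_{p_1},x_{p_2},x_{p_3}).$$
Here $g_{p_1p_2p_3}=|x|^{-4}\sum_{p_0}\delta\omega(p_0,\dots,p_3)\,x_{p_0}$ where $x_{p_1}x_{p_2}x_{p_3}>0$, and $g_{p_1p_2p_3}=0$ elsewhere. The support of $x$ has diameter at most $2|x|$, so these Borel functions are uniformly bounded.

Both series converge absolutely. To see this, let $f$ be an $l$-dimensional chart and let $u$ be an $L$-Lipschitz map from its image to $\ell^1(K)$. Then $u\circ f$ is differentiable almost everywhere. Expanding determinants in an Auerbach basis of the norm $\operatorname{md}f$ gives
$$\sum_{p_1,\dots,p_l}\big|\det D(u_{p_1}\circ f,\dots,u_{p_l}\circ f)\big|\le l!\,L^l\,\mathbf J(\operatorname{md}f).$$
Consequently
$$|\Omega(T)|\le C\,\mathbf M(T),\qquad |\hat\omega(Z)|\le C_s\,\mathbf M(Z)\ \text{ if }|x|\ge s\text{ on }\operatorname{spt}Z.\tag{5.2}$$
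The first constant depends only on the constant in the bound for $\delta\omega$.

Almost everywhere in a chart with image in $X^+$, we have
$$\begin{aligned}\sum\omega(p_1,p_2,p_3)\,d\nu_{p_1}\wedge d\nu_{p_2}\wedge d\nu_{p_3}
&=\sum\delta\omega(p_0,\dots,p_3)\,\nu_{p_0}\,d\nu_{p_1}\wedge d\nu_{p_2}\wedge d\nu_{p_3}\\
&=|x|^{-4}\sum\delta\omega(p_0,\dots,p_3)\,x_{p_0}\,dx_{p_1}\wedge dx_{p_2}\wedge dx_{p_3}.\end{aligned}$$
The first equality uses $\sum\nu_p=1$ and $\sum d\nu_p=0$. In the second, the terms containing $d|x|$ cancel because $\delta\omega$ is alternating. Also $dx_p=0$ almost everywhere on $\{x_p=0\}$. Hence
$$\Omega(T)=\hat\omega(\partial T)\quad\text{for }T\in\mathbf I_3(X)\text{ with compact support in }X^+.\tag{5.3}$$

**Lemma 5.4.** *Every integral $2$-cycle $Z$ with compact support in $X^+$ satisfies $|\hat\omega(Z)|\le C\,\mathbf M(Z)^{3/2}$.*

*Proof.* Let $\beta$ be a Lipschitz $2$-cycle in $X^+$, and let $V>\operatorname{Vol}(\beta)$. By Theorem B(b) and Lemma 5.3, $\beta$ bounds a Lipschitz chain in $X^+$ of mass at most $CV^{3/2}$. By (5.2) and (5.3), $|\hat\omega([\beta])|\le CV^{3/2}$.

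The space $X$ is $2$-regular. By Theorem A(ii), $Z$ is a limit in mass of Lipschitz cycles that lie in a fixed set $\{|x|\ge s\}$ and whose volumes tend to $\mathbf M(Z)$. Pass to the limit using (5.2). ∎

### 5.4. Proof of Theorem C(a)

Take $K$ and $\omega$ from Lemma 5.1. Embed $K$ isometrically in $E=C(K)$, and let $X=X(K)$. For $p$ of level $j$ put
$$v_p=\big(p,\ C_1(r_j/j)\mathbf 1_p\big).$$
Choose $C_1$ so large that $C_1r_j/j$ exceeds the diameter of every tuple containing $p$ in any of the chains $z_i,b_i$. The affine simplex on the points $v_p$ of such a tuple then lies in $X^+$.

In this way $z_j$ and $b_j$ become Lipschitz chains in $X^+$. Denote their currents by $Z_j$ and $B_j$. They lie within $Cr_j$ of $(o,0)$, and
$$\mathbf M(Z_j)\le C2^j(r_j/j)^2=\frac{C}{r_jj^2},\qquad \mathbf M(B_j)\le Cj2^j(r_j/j)^3=\frac C{j^2}.\tag{5.4}$$

The map $\nu$ sends the affine triangle $(v_{p_0},v_{p_1},v_{p_2})$ projectively onto $(\mathbf 1_{p_0},\mathbf 1_{p_1},\mathbf 1_{p_2})$. So $\hat\omega$ takes the value $\omega(p_0,p_1,p_2)$ on this triangle. Therefore $\hat\omega(Z_j)=1$, and $\Omega(B_j)=0$ by (5.3).

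By (5.4), the cone over $Z_j$ from $(o,0)$ in $E\times\ell^1(K)$ has mass $O(j^{-2})$. So $Z_j\to0$ weakly. The series $\sum_{j\ge j_0}B_j$ converges in mass, and its boundary is therefore $Z_{j_0}$. By Theorem B(b) and Lemma 5.3, $Z_{j_0}$ also bounds an integral current $T_0$ with compact support in $X^+$. By (5.3), $\Omega(T_0)=1$. Thus
$$T=T_0-\sum_{j\ge j_0}B_j$$
is a compactly supported integral $3$-cycle with $\Omega(T)=1$.

*This cycle is not an $\mathbf N$-limit of integral currents $T_i$ with compact support in $X^+$.* Otherwise $\Omega(T_i)\to1$ by (5.2), whereas $|\Omega(T_i)|\le C\,\mathbf M(\partial T_i)^{3/2}\to0$ by (5.3) and Lemma 5.4.

Let $X_1=X\times\ell^2$, which is Lipschitz $m$-connected for all $m$. For $k=3+d$, consider $T\times[0,1]^d$ in $X\times\mathbb R^d\subset X_1$. Suppose that it is an $\mathbf N$-limit of Lipschitz chains $\alpha_i$. After projecting to $X\times\mathbb R^d$ and applying Lemma 5.3, we may assume that they lie in $X^+\times\mathbb R^d$. For $d=0$ this is already a contradiction.

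For $d>0$, slice by the projection $\pi$ to $\mathbb R^d$. By [AK, Theorems 5.6 and 5.7], almost all slices of an integral current $S$ are integral, and $\int\mathbf N(\langle S,\pi,v\rangle)\,dv\le\mathbf N(S)$. So for suitable $v_i\in(0,1)^d$, the slices $\langle[\alpha_i],\pi,v_i\rangle$, viewed in $X$, converge in normal mass to $\pm T$. They have compact support in $X^+$, which is again a contradiction. ∎

### 5.5. Proof of Theorem C(b)

Let $K'=\{o\}\cup\bigcup_jH_j\subset K$ and $X_2=X(K')$. This space contains the cycles $Z_j$. By (5.4),
$$\operatorname{diam}(\operatorname{spt}Z_j)\,\mathbf M(Z_j)\le Cj^{-2}.$$

Let $\omega_j$ equal $\omega$ on $H_j^3$ and zero on all other triples in $K'$. The patch about a point of $H_j$ meets $K'$ only in $H_j$. So the proof of Lemma 5.1(1) gives $|\delta\omega_j|\le C\operatorname{diam}^3$ on $K'$, uniformly in $j$. Let $\hat\omega_j$ and $\Omega_j$ be the associated functionals.

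For $p\in H_j$, the function $\nu_p$ has a Lipschitz extension to $X_2$. To see this, let $a=d(p,K'\setminus\{p\})>0$. Where $0<|x|<a/4$, either $|y-p|<a/4$ and $\nu_p=1$, or $|y-p|>3a/4$ and $\nu_p=0$. So on this set $\nu_p$ is a Lipschitz function of $y$. It is also bounded, and Lipschitz on $\{|x|\ge a/8\}$. This gives the extension.

Thus $\hat\omega_j$ is a finite sum that makes sense for all integral $2$-currents in $X_2$. The countable set $X_2\setminus X_2^+$ carries no mass for integral $3$-currents. So the proof of (5.3) applies to every $S\in\mathbf I_3(X_2)$. If $\partial S=Z_j$, then
$$1=\hat\omega_j(Z_j)=\Omega_j(S)\le C\,\mathbf M(S),$$
with $C$ independent of $j$. ∎

**Remark.** For these cycles one can take $F=Cj^{-2}$ and $V=C2^j$ in Theorem B. So the logarithmic factor there cannot be removed: for $m=2$, its exponent $3$ cannot be lowered below $2$.
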